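\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ex}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\zset}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Search}{{\sf Search}}

\begin{document}

\title[The random-cluster measure for $q<1$]{Existence and uniqueness of the random-cluster measure\\ for $q<1$ by partial rejection}
\author{Claude}
\date{Autonomous unpublished manuscript}

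\begin{abstract}
We construct the infinite-volume random-cluster measure with cluster weight $0<q<1$, where the FKG inequality fails. The wired measures converge on every connected, locally finite graph. On $\zset^d$ all boundary conditions give the same limit, for every dimension $d$ and every edge parameter $p$. The method also yields wired limits for the arboreal gas and for random connected subgraphs, and a unique limit for the arboreal gas on $\zset^2$. In place of the FKG inequality we use the loop invariant of partial rejection sampling, applied to a directed representation of the model. As a by-product, edges with a common endpoint are negatively correlated in every finite graph.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{random-cluster model} of Fortuin and Kasteleyn~\cite{FK72} is a percolation model in which every cluster carries a weight $q>0$. On a finite graph $H=(V,E)$ with edge parameters $p_e$, it gives a set $\omega\subseteq E$ of open edges the probability
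\[
\phi_H(\omega)\propto q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),
\]
where $k(\omega)$ is the number of clusters, that is, components of $(V,\omega)$. Integer values $q\geq2$ correspond to the Ising and Potts models. Limits with $q\to0$ give random forests, spanning trees and connected subgraphs.

On an infinite graph the model has to be defined by a limit. Let $G$ be infinite, connected and locally finite, with vertex set $\VV$, and give every edge the parameter $p\in(0,1)$. For a finite set $\Lambda\subset\VV$, let $E_\Lambda$ be the set of edges that meet $\Lambda$, and $\partial\Lambda$ the set of their endpoints outside $\Lambda$. A \emph{boundary condition} is a partition $\xi$ of $\partial\Lambda$. We write $\phi^\xi_\Lambda$ for the random-cluster measure on $(\Lambda\cup\partial\Lambda,E_\Lambda)$ with each block of $\xi$ identified to a single vertex. The \emph{wired} measure $\phi^1_\Lambda$ is the one with a single block. An event is \emph{local} if it depends on finitely many edges, and limits $\Lambda\uparrow\VV$ are taken over all finite sets, ordered by inclusion.

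For $q\geq1$ the FKG inequality makes $\phi^1_\Lambda$ monotone in $\Lambda$, and convergence follows. For $q<1$ that inequality is false. Compactness still gives subsequential limits, but whether the limit itself exists, even on $\zset^2$, is a long-standing question; see \cite{Gri95} and \cite[Chapter~4]{Gri06}. Our aim is to answer it.

\begin{theorem}\label{thm:exist}
Let $0<p<1$ and $0<q\leq1$. On every infinite, connected, locally finite graph, $\phi^1_\Lambda$ converges weakly as $\Lambda\uparrow\VV$. The limit $\phi^1$ is invariant under all automorphisms of the graph.
\end{theorem}

Section~\ref{sec:exist} contains the proof. On lattices we obtain much more.

\begin{theorem}\label{thm:unique}
Let $0<p<1$ and $0<q\leq1$. Let $G$ be $\zset^d$, or more generally any graph as above on which $\phi^1$ almost surely has at most one infinite cluster. Then, for every local event $\calA$,
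\[
\lim_{\Lambda\uparrow\VV}\ \max_\xi\big|\phi^\xi_\Lambda(\calA)-\phi^1(\calA)\big|=0 .
\]
\end{theorem}

This is proved in Section~\ref{sec:unique}. There is no exceptional value of $p$. It follows that the free, wired and periodic limits on $\zset^d$ exist and coincide, and that the edge density is continuous in $p$ (Corollary~\ref{cor:zd}). For large $q$, by contrast, the free and wired limits differ at the critical point~\cite{Gri06}.

Our tool comes from perfect simulation. In their work on the hard disks model, Guo and Jerrum~\cite{GJ21} derive the correctness of partial rejection sampling~\cite{GJL19} from a loop invariant. Conditional on the set of bad points, the configuration outside the region to be resampled is an exact sample of the model on what remains. We establish an invariant of this kind for the random-cluster model, in which the rejected region becomes part of the wired boundary. A rejection therefore always leads to an instance with a larger boundary, and this allows us to compare different boundaries by induction.

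The simplest such comparison is a correlation inequality, also proved in Section~\ref{sec:exist}.

\begin{theorem}\label{thm:adjacent}
Let $0<q\leq1$, and let $H$ be a finite graph with arbitrary parameters $p_e\in[0,1]$. If the distinct edges $e$ and $f$ share an endpoint, then
\[
\phi_H(e,f\in\omega)\leq\phi_H(e\in\omega)\,\phi_H(f\in\omega).
\]
\end{theorem}

The method extends to two limits of the model. The \emph{arboreal gas} with parameter $\beta>0$ gives each forest $\omega$ probability proportional to $\beta^{|\omega|}$. The \emph{connected subgraph model} is percolation with parameter $p$, conditioned on there being a single cluster. Boundary conditions are defined as before, by identifying vertices. Theorem~\ref{thm:adjacent} passes to both models by continuity, and in Section~\ref{sec:zero} we prove the following.

\begin{theorem}\label{thm:zero}
On every infinite, connected, locally finite graph, the wired arboreal gas converges as $\Lambda\uparrow\VV$ for every $\beta>0$, and the wired connected subgraph model converges for every $p\in(0,1)$. If the graph is recurrent, for example $\zset^2$, then the arboreal gas converges to the same limit uniformly over all boundary conditions.
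\end{theorem}

To our knowledge, convergence and uniqueness for $q<1$ on $\zset^d$ were previously known only for $p$ outside an interval around the phase transition. The classical ranges come from comparison with independent percolation~\cite{Gri06}, and they were enlarged by Beffara, Faipeur and Oke~\cite{BFO25}. For the arboreal gas, Bauerschmidt, Crawford, Helmuth and Swan~\cite{BCHS21} proved that there is no percolation in two dimensions, and Bauerschmidt, Crawford and Helmuth~\cite{BCH24} that there is percolation for $d\geq3$ and large $\beta$. Halberstam and Hutchcroft~\cite{HH24} studied the infinite trees of translation-invariant Gibbs measures. These works have to allow for dependence on a subsequence or on the choice of Gibbs measure. The uniform spanning tree is the case that has long been understood~\cite{Pem91}.

The expected route to Theorem~\ref{thm:exist} has been the conjecture that \emph{all} pairs of edges are negatively correlated when $q<1$; see \cite{Kah00,GW04,Gri06}. That inequality is known for series-parallel graphs~\cite{Wag08}, and in general with an extra factor of~2~\cite{BH20}. Huang~\cite{Hua23} proved it for adjacent edges in the arboreal gas when $\beta$ is sufficiently large. We do not prove the full conjecture. It turns out that adjacent edges suffice for the wired limit.

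Several ingredients are borrowed. The passage between directed and undirected percolation is classical~\cite{McD81}. At $q=0$ our rejection step is the cluster-popping of Gorodezky and Pak~\cite{GP14}, which generalises Wilson's algorithm~\cite{Wil96} and which Guo and Jerrum~\cite{GJ19} applied to network reliability. The induction in Lemma~\ref{lem:mono}(a) is the one familiar from Shearer's form of the local lemma~\cite{She85,SS05}. For forests, a recursion with the same signs as~\eqref{eq:rec} can be read off from the fermionic formula of~\cite{CJSSS04}. The new points are a rejection step for $q>0$, which rests on an adaptively chosen vertex order, and the comparison of boundary conditions in Lemma~\ref{lem:minor}.

We obtain no rate of convergence, and no information on the location of the critical point. For the arboreal gas in dimension $d\geq3$ we do not show that other boundary conditions give the wired limit.

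\section{The rejection step}\label{sec:step}

Let $H=(V,E)$ be a finite multigraph with parameters $p_e\in[0,1]$, and let $0<q\leq1$. The values $p_e=0$ and $p_e=1$ represent deletion and contraction. The symbols $\Pp$ and $\Ex$ always refer to \emph{independent} edges or arcs, and $\Ex[X;\calA]$ means $\Ex[X\mathbf 1_\calA]$. Paths may have length zero. We write $A\conn B$ if an open path joins some vertex of $A$ to some vertex of $B$, and we abbreviate $B\cup\{x\}$ to $B\cup x$.

For a set $B\subseteq V$ of \emph{roots}, let $k_B(\omega)$ be the number of clusters that contain no root. Put
\[
Z(B)=\Ex q^{k_B}
\qquad\text{and}\qquad
\mu^B(\calA)=\Ex[q^{k_B};\calA]/Z(B).
\]
Thus $\mu^B$ is the random-cluster measure with $B$ wired, and $\mu^\emptyset=\mu^{\{o\}}=\phi_H$ for any vertex~$o$. Observe that $Z(B)$ does not depend on the parameters of edges with both ends in $B$, and that
\begin{equation}\label{eq:trivial}
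q^{|A|}Z(B\cup A)\leq Z(B)\leq Z(B\cup A).
\end{equation}

For Theorem~\ref{thm:unique} we must also keep track of one connection event. Fix disjoint sets $R,U\subseteq V$. For $B\supseteq R\cup U$, let $T=T(B)$ be the set of vertices joined to $R$ by an open path with no vertex in $B\setminus(R\cup U)$, and let $S=S(B)$ be the set of vertices joined to $B$. Define
\[
\calC(B)=\{U\subseteq T(B)\}
\qquad\text{and}\qquad
Y(B)=Y_{R,U}(B)=\Ex[q^{k_B};\calC(B)].
\]
If $U=\emptyset$ then $Y=Z$. For Theorems \ref{thm:exist} and~\ref{thm:adjacent} it is enough to take $R=U=\emptyset$.

Rejection takes place in the \emph{directed model}. Each edge $e$ is replaced by two opposite arcs, each open with probability $p_e$, and all arcs are independent. The \emph{arcs of} a vertex are those that leave it. A vertex \emph{reaches} a set if an open directed path leads from the vertex to the set. In this model $T$ and $S$ are defined by directed paths to $R$ and to $B$.

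Clusters are replaced by leaders. Given an ordering $\pi$ of $V\setminus B$, call $u\in V\setminus B$ a \emph{leader} if it reaches neither $B$ nor any vertex that precedes $u$ in $\pi$. Let $L(B,\pi)$ be the number of leaders.

We number the vertices once and for all. Algorithm~\ref{alg:search} takes a set $A$ disjoint from $B$, and returns a candidate $C$ for rejection together with an ordering $\pi^*$ in which $C$ comes first.

\begin{algorithm}
\caption{The search for a bad set}\label{alg:search}
\begin{algorithmic}
\STATE $\Search(A,B)$
\STATE List the vertices of $A$ in numerical order
\WHILE{an open arc leads from a listed vertex to an unlisted vertex outside $B$}
\STATE Append the lowest-numbered such vertex to the list
\ENDWHILE
\STATE Let $C$ be the set of listed vertices, and call $C$ \emph{bad} if no open arc leaves it
\STATE Append the rest of $V\setminus B$ in numerical order, and let $\pi^*$ be the resulting list
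\RETURN $C$ and $\pi^*$
\end{algorithmic}
\end{algorithm}

The set $C$ is bad exactly when $A\cap S=\emptyset$, and it is then the set of all vertices reachable from $A$. The ordering $\pi^*$ is random, but it is \emph{adapted}: its $(j+1)$st vertex is determined by the arcs of its first $j$ vertices.

The link with partial rejection is as follows. Suppose that $x$ is a root which we wish to release, leaving the roots $B$. Run $\Search(\{x\},B)$. The vertex $x$ becomes a leader precisely when $C$ is bad. To charge it the weight $q$, we reject a bad set with probability $1-q$. We shall not iterate this step as a sampler would. All we need is the law of what is left after one rejection.

\section{The invariant}\label{sec:invariant}

We first check that leaders count clusters.

\begin{lemma}\label{lem:fixed}
For every fixed ordering $\pi$, the triple $(T,S,L(B,\pi))$ in the directed model has the same law as $(T,S,k_B)$ in percolation.
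\end{lemma}

\begin{proof}
For any graph and any vertex set $D$, the set of vertices that reach $D$ has the same law as the set of vertices joined to $D$. To see this, grow the set from $D$. At each step choose an untested edge from an outside vertex $u$ to an inside vertex $v$, and add $u$ if the test succeeds. In percolation we test the edge, and in the directed model we test the arc from $u$ to $v$. No edge is tested twice, so the two processes have the same law. Nothing is revealed about edges or arcs with both ends outside the final set.

Suppose first that $B=\emptyset$. The first vertex of $\pi$ is a leader. Let $D$ be the set of vertices that reach it. No other vertex of $D$ is a leader, and no vertex outside $D$ reaches $D$. So the remaining leaders are those of $H-D$. By induction on $|V|$, the number of leaders is distributed as the number of clusters.

In general, first grow $T$ from $R$, in the graph obtained by removing $B\setminus(R\cup U)$. We claim that, in both models, $S\setminus T$ consists of the vertices with a path to $B\setminus T$ in $H-T$. Indeed, take a path from $v\in S\setminus T$ to $B$ and stop it at its first vertex in $B$. If it met $T$, then $v$ would belong to $T$. The converse inclusion is clear. We may therefore grow $S\setminus T$ from $B\setminus T$ in $H-T$, and conclude that $(T,S)$ has the same law in the two models.

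Finally, $L(B,\pi)$ is the number of leaders of $H-S$ with no roots, while $k_B$ is the number of clusters of $H-S$. Nothing inside $H-S$ has been revealed, so the case $B=\emptyset$ applies.
\end{proof}

The order may also be chosen as we go along.

\begin{lemma}\label{lem:adapted}
Lemma~\ref{lem:fixed} remains true for the random ordering $\pi^*$.
\end{lemma}

\begin{proof}
Let $\pi_j$ agree with $\pi^*$ in its first $j$ positions and list the other vertices in numerical order. Then $\pi_0$ is fixed and $\pi_{|V\setminus B|}=\pi^*$. It suffices to show that the law of $(T,S,L(B,\pi_j))$ is unchanged when $j$ is increased by one.

Let $J$ be the set of the first $j$ vertices of $\pi^*$. Condition on these vertices, their order and their arcs. Since $\pi^*$ is adapted, this determines both $\pi_j$ and $\pi_{j+1}$, and leaves all other arcs independent with their original probabilities.

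Condition further on the set $D$ of vertices that reach $B\cup J$, and on the arcs of all vertices in $D$. The only information obtained about vertices outside $D$ is that their arcs into $D$ are closed. Hence the arcs inside $V\setminus D$ still have their original law.

Every open path ending in $B\cup J$ lies in $D$. So the conditioning determines $T$, $S$ and the leaders in $J$, and these leaders are the same for the two orderings. No vertex of $D\setminus(B\cup J)$ is a leader in either ordering. The leaders outside $D$ are those of $H-D$ with no roots. By Lemma~\ref{lem:fixed}, their number is distributed as the number of clusters of $H-D$, whichever ordering is used.
\end{proof}

We can now state the invariant. Given the bad set $C$, what remains is the model with roots $B\cup C$. Moreover, the weight of $C$ itself does not depend on the roots.

\begin{lemma}\label{lem:invariant}
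There are numbers $w_A(C)\geq0$, for $A\subseteq C\subseteq V$, not depending on $B$, $R$ or $U$, such that, whenever $B\supseteq R\cup U$ and $A\cap B=\emptyset$,
\[
\Ex\big[q^{k_B};\,A\nconn B,\ \calC(B)\big]
=\sum_{C:\,A\subseteq C\subseteq V\setminus B}w_A(C)\,Y(B\cup C).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:adapted}, the left-hand side equals
\[
\Ex\big[q^{L(B,\pi^*)};\,A\cap S(B)=\emptyset,\ U\subseteq T(B)\big]
\]
in the directed model. Let $\calB_C$ be the event that the set of vertices reachable from $A$ is $C$. It depends only on the arcs of vertices in $C$. The event $A\cap S(B)=\emptyset$ is the disjoint union of the $\calB_C$ with $A\subseteq C\subseteq V\setminus B$.

On such an event $\calB_C$, the search lists $C$ first, in the same order as $\Search(A,\emptyset)$ would. No open path leaves $C$. So the number $\ell$ of leaders in $C$ is a function of the arcs of vertices in $C$, and this function does not involve $B$. Set
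\[
w_A(C)=\Ex[q^\ell;\calB_C].
\]
The other leaders are exactly the leaders for the root set $B\cup C$ and the numerical ordering $\pi$. Also, an open path to $R$ cannot enter $C$, so $T(B)=T(B\cup C)$ on $\calB_C$.

Both $L(B\cup C,\pi)$ and $T(B\cup C)$ are functions of the arcs of vertices outside $C$. By independence, the contribution of $\calB_C$ is
\[
w_A(C)\,\Ex\big[q^{L(B\cup C,\pi)};\,U\subseteq T(B\cup C)\big].
\]
By Lemma~\ref{lem:fixed}, this is $w_A(C)\,Y(B\cup C)$.
\end{proof}

\section{Existence (Proofs of Theorems \ref{thm:exist} and~\ref{thm:adjacent})}\label{sec:exist}

Put $s=q^{-1}-1\geq0$, and let $x\notin B$. We have $k_B=k_{B\cup x}+1$ if $x\nconn B$, and $k_B=k_{B\cup x}$ otherwise. Thus
\begin{equation}\label{eq:release}
q^{k_B}=q^{k_{B\cup x}}-s\,q^{k_B}\mathbf 1_{x\nconn B}.
\end{equation}
Taking expectations, and applying Lemma~\ref{lem:invariant} with $A=\{x\}$ and $R=U=\emptyset$, gives
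\begin{equation}\label{eq:rec}
Z(B)=Z(B\cup x)-s\sum_{C:\,x\in C\subseteq V\setminus B}w_{\{x\}}(C)\,Z(B\cup C).
\end{equation}
The subtracted term is the total weight of the rejections.

There is a companion for $Y$. We have $\calC(B\cup x)\subseteq\calC(B)$. The two events coincide when $x\nconn B$, as no open path to $R$ can then visit $x$. Integrating \eqref{eq:release} over $\calC(B\cup x)$ and applying Lemma~\ref{lem:invariant} therefore gives
\begin{equation}\label{eq:recY}
Y(B)\geq Y(B\cup x)-s\sum_{C:\,x\in C\subseteq V\setminus B}w_{\{x\}}(C)\,Y(B\cup C).
\end{equation}

\begin{lemma}\label{lem:mono}
Let $B\subseteq B'\subseteq V$.
\begin{enumerate}
\item[(a)] For every $A\subseteq V$, we have $Z(B\cup A)/Z(B)\geq Z(B'\cup A)/Z(B')$.
\item[(b)] If $R\cup U\subseteq B$, then $Y(B)/Z(B)\geq Y(B')/Z(B')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by induction on $|V\setminus B|$, the case $B=V$ being trivial.

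For (a), consider first $A=\{x\}$. If $x\in B'$, the claim follows from~\eqref{eq:trivial}. Otherwise, by~\eqref{eq:rec},
\[
\frac{Z(B)}{Z(B\cup x)}
=1-s\sum_{C:\,x\in C\subseteq V\setminus B}w_{\{x\}}(C)\,\frac{Z(B\cup C)}{Z(B\cup x)}.
\]
Replace $B$ by $B'$. Some non-negative terms disappear from the sum. None of the others increases, by the induction hypothesis for $B\cup x\subseteq B'\cup x$. Hence $Z(B)/Z(B\cup x)\leq Z(B')/Z(B'\cup x)$, as required.

If $A\subseteq B$ there is nothing to prove. For any other $A$, choose $x\in A\setminus B$ and write
\[
\frac{Z(B\cup A)}{Z(B)}=\frac{Z(B\cup x)}{Z(B)}\cdot\frac{Z(B\cup A)}{Z(B\cup x)}.
\]
The first factor has just been dealt with, and the induction hypothesis covers the second.

For (b), we may assume that there is a vertex $x\in B'\setminus B$. Put $a=Y(B\cup x)/Z(B\cup x)$. By the induction hypothesis, $Y(B')\leq aZ(B')$, and $Y(B\cup C)\leq aZ(B\cup C)$ whenever $x\in C$. Substituting the latter into \eqref{eq:recY} and comparing with \eqref{eq:rec} gives $Y(B)\geq aZ(B)$.
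\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adjacent}]
Let $e=\{o,u\}$ and $f=\{o,v\}$, and let $Z$ refer to $H$ with these two edges deleted. Take $o$ as the root. Opening $e$ or $f$ has the same effect on the weight as making $u$ or $v$ a root. So the four states of $(e,f)$ have probabilities proportional to
\begin{gather*}
(1-p_e)(1-p_f)Z(\{o\}),\qquad p_e(1-p_f)Z(\{o,u\}),\\
(1-p_e)p_fZ(\{o,v\}),\qquad p_ep_fZ(\{o,u,v\}).
\end{gather*}
The covariance is a non-negative multiple of $Z(\{o\})Z(\{o,u,v\})-Z(\{o,u\})Z(\{o,v\})$. This is at most zero by Lemma~\ref{lem:mono}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $F$ be a finite set of edges and $A$ the set of their endpoints. For $\Lambda\supseteq A$, let $Z_\Lambda$ refer to the graph $(\Lambda\cup\partial\Lambda,E_\Lambda)$, and $Z^F_\Lambda$ to the same graph with $F$ deleted. Define
\[
r_\Lambda=\frac{Z_\Lambda(\partial\Lambda)}{Z_\Lambda(\partial\Lambda\cup A)}
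\qquad\text{and}\qquad
r^F_\Lambda=\frac{Z^F_\Lambda(\partial\Lambda)}{Z^F_\Lambda(\partial\Lambda\cup A)}.
\]
The two denominators are equal, since edges between roots are irrelevant. Therefore
\begin{equation}\label{eq:closed}
\phi^1_\Lambda(\omega\cap F=\emptyset)=(1-p)^{|F|}\,r^F_\Lambda/r_\Lambda .
\end{equation}

If $\Lambda\subseteq\Lambda'$, then the ratios for $\Lambda$ can be computed in the graph for $\Lambda'$, by making every vertex outside $\Lambda$ a root. Lemma~\ref{lem:mono}(a) shows that $r_\Lambda$ and $r^F_\Lambda$ are both non-increasing in~$\Lambda$. By \eqref{eq:trivial} they lie in $[q^{|A|},1]$. So they have positive limits, and \eqref{eq:closed} converges.

By inclusion--exclusion, the probability of every local event converges. An automorphism merely permutes the finite sets $\Lambda$, respecting inclusion, so it preserves the limit.
\end{proof}

\section{Uniqueness (Proof of Theorem~\ref{thm:unique})}\label{sec:unique}

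We return briefly to a finite graph. Let $R,W,X\subseteq V$, with $X$ disjoint from $R\cup W$. One should think of $W$ as a window under observation, and of $X$ as distant roots that are about to be released. Let $\calG$ be the event
\[
\text{every $v\in W$ with $v\conn X$ is joined to $R$ by an open path that avoids $X$.}
\]
On $\calG$, no vertex of the window relies on $X$ for its connection to the roots. The next lemma says that this part of the measure survives the release of $X$.

\begin{lemma}\label{lem:minor}
If the event $\calA$ depends only on edges with both ends in $W$, then
\[
\mu^R(\calA)\geq\mu^{R\cup X}(\calA\cap\calG).
\]
\end{lemma}

\begin{proof}
Put $\gamma=Z(R\cup W\cup X)/Z(R\cup W)$. We first prove that
\begin{equation}\label{eq:key}
\Ex[q^{k_{R\cup X}};\calG]\leq\gamma\,Z(R).
\end{equation}

Split $\calG$ according to the set $U$ of vertices of $W\setminus R$ that are joined to $R$ avoiding $X$. Write $A=W\setminus(R\cup U)$ and $B=R\cup U\cup X$. The part of $\calG$ corresponding to $U$ is exactly $\calC(B)\cap\{A\nconn B\}$, and on it $k_{R\cup X}=k_B$. By Lemma~\ref{lem:invariant},
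\begin{equation}\label{eq:expand}
\Ex[q^{k_{R\cup X}};\calG]
=\sum_{U\subseteq W\setminus R}\ \ \sum_{C:\,A\subseteq C\subseteq V\setminus(R\cup U\cup X)}
w_A(C)\,Y_{R,U}(R\cup U\cup C\cup X).
\end{equation}
If $X$ is replaced by the empty set then $\calG$ is certain, and \eqref{eq:expand} becomes an expansion of $Z(R)$. That expansion has non-negative terms, and includes every pair $(U,C)$ that occurs in~\eqref{eq:expand}.

Fix such a pair and let $D=R\cup U\cup C$. This set contains $R\cup W$. By parts (b) and (a) of Lemma~\ref{lem:mono}, in that order,
\[
Y_{R,U}(D\cup X)\leq\frac{Z(D\cup X)}{Z(D)}\,Y_{R,U}(D)\leq\gamma\,Y_{R,U}(D).
\]
Summing over $(U,C)$ proves~\eqref{eq:key}.

Now let $\eta$ be an assignment of states to the edges inside $W$. We also write $\eta$ for the corresponding event. Apply \eqref{eq:key} to the graph in which these edges have parameters $0$ or $1$ according to $\eta$. This does not change $\gamma$, because $W$ consists of roots in both its numerator and its denominator. After multiplying by $\Pp(\eta)$ we obtain, in the original graph,
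\[
\Ex[q^{k_{R\cup X}};\eta\cap\calG]\leq\gamma\,\Ex[q^{k_R};\eta].
\]
Lemma~\ref{lem:mono}(a) gives $\gamma\leq Z(R\cup X)/Z(R)$. Hence $\mu^{R\cup X}(\eta\cap\calG)\leq\mu^R(\eta)$, and we sum over the assignments $\eta$ in $\calA$.
\end{proof}

We apply the lemma to $(\Lambda\cup\partial\Lambda,E_\Lambda)$, with a boundary condition $\xi$ represented by extra edges of parameter $1$ inside $\partial\Lambda$. Take $X=\partial\Lambda$, $W\subseteq\Lambda$ and $R=\{o\}$, where $o\in\Lambda$. Then $\mu^R=\phi^\xi_\Lambda$ and $\mu^X=\phi^1_\Lambda$, and the event $\calG$ does not involve the extra edges. Since $q^{k_{R\cup X}}\geq q^{k_X}$, inequality \eqref{eq:trivial} gives $\mu^{R\cup X}\geq q\mu^X$. Consequently, for every $\xi$ and every $\calA$ as in the lemma,
\begin{equation}\label{eq:minor}
\phi^\xi_\Lambda(\calA)\geq q\,\phi^1_\Lambda(\calA\cap\calG).
\end{equation}
So all boundary conditions share a common part. We shall show that its mass stays bounded below as the window grows.

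Three standard facts will be used. The first is the \emph{domain Markov property}~\cite{Gri06}. Consider any finite graph in which the edges meeting $\Lambda_0$ are those of $E_{\Lambda_0}$. Conditional on all other edges, the random-cluster measure on $E_{\Lambda_0}$ is $\phi^\zeta_{\Lambda_0}$, where $\zeta$ is the partition of $\partial\Lambda_0$ induced by the other open edges.

The second is \emph{finite energy}. Given all other edges, an edge is open with probability between $p$ and $p/(p+q(1-p))<1$. These bounds pass to weak limits, and so hold for $\phi^1$.

The third is the theorem of Burton and Keane~\cite{BK89}: a translation-invariant percolation measure on $\zset^d$ with finite energy almost surely has at most one infinite cluster. By Theorem~\ref{thm:exist} it applies to $\phi^1$. The same holds on every amenable transitive graph~\cite[Chapter~7]{LP16}.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
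Let $\calH$ be the event that either there is no infinite cluster, or the cluster of $o$ is infinite. We can choose the vertex $o$ so that $h=\phi^1(\calH)>0$.

Fix a local event $\calA$. For sets $\Lambda$ such that $\calA$ is determined by $E_\Lambda$, put
\[
\osc(\Lambda)=\max_\xi\phi^\xi_\Lambda(\calA)-\min_\xi\phi^\xi_\Lambda(\calA).
\]
By the domain Markov property, $\osc$ is non-increasing in $\Lambda$. We show that for each such $\Lambda_0$ there is a $\Lambda$ with
\begin{equation}\label{eq:contract}
\osc(\Lambda)\leq(1-qh/4)\osc(\Lambda_0).
\end{equation}
This forces $\inf_\Lambda\osc(\Lambda)=0$, which together with Theorem~\ref{thm:exist} proves the result. The set $\Lambda$ is chosen in three steps.

First take $\Lambda_1\supseteq\Lambda_0\cup\partial\Lambda_0$, and let $F=E_{\Lambda_1}\setminus E_{\Lambda_0}$. Call a configuration $\eta$ on $F$ \emph{sealed} if at most one of its clusters meets both $\partial\Lambda_0$ and $\partial\Lambda_1$. In that case the partition of $\partial\Lambda_0$ induced by the edges outside $E_{\Lambda_0}$ is a function $\zeta(\eta)$ of $\eta$ alone. The reason is that two clusters of $\eta$ can be joined through edges outside $E_{\Lambda_1}$ only if both meet $\partial\Lambda_1$.

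By finite energy, closing all edges of $E_{\Lambda_0}$ turns $\phi^1$ into a measure that is absolutely continuous with respect to $\phi^1$. So the edges outside $E_{\Lambda_0}$ almost surely form at most one infinite cluster. Once $\Lambda_1$ is large enough, the finite clusters meeting $\partial\Lambda_0$ lie inside $\Lambda_1$, and the remaining vertices of $\partial\Lambda_0$ are joined to one another within $F$. We can therefore fix $\Lambda_1$ so that the configuration on $F$ is sealed with $\phi^1$-probability at least $1-h/4$. Put $W=\Lambda_1\cup\partial\Lambda_1$.

Next take $\Lambda_2\supseteq W\cup\{o\}$. Let $\calG'$ be the local event that, using only open edges of $E_{\Lambda_2}$, every vertex of $W$ that is joined to $\partial\Lambda_2$ is also joined to $o$. Almost every configuration in $\calH$ belongs to $\calG'$ for all large $\Lambda_2$, because every vertex of $W$ lies in a finite cluster or in the cluster of $o$. Fix $\Lambda_2$ so that $\phi^1(\calG')\geq3h/4$.

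The local event $\{\text{sealed}\}\cap\calG'$ now has $\phi^1$-probability at least $h/2$. Finally, use Theorem~\ref{thm:exist} to choose $\Lambda\supseteq\Lambda_2\cup\partial\Lambda_2$ for which it has $\phi^1_\Lambda$-probability at least $h/4$.

With $R=\{o\}$ and $X=\partial\Lambda$ we have $\calG'\subseteq\calG$. For sealed $\eta$, put $m(\eta)=q\,\phi^1_\Lambda(\eta\cap\calG')$, and let $M$ be the sum of these numbers. Then $M\geq qh/4$, and \eqref{eq:minor} gives $\phi^\xi_\Lambda(\eta)\geq m(\eta)$ for every $\xi$. By the domain Markov property,
\[
\phi^\xi_\Lambda(\calA)=\sum_{\eta\text{ sealed}}m(\eta)\,\phi^{\zeta(\eta)}_{\Lambda_0}(\calA)+(1-M)\,a_\xi ,
\]
where $a_\xi$ is a convex combination of the numbers $\phi^\zeta_{\Lambda_0}(\calA)$. The sum does not depend on $\xi$, and \eqref{eq:contract} follows.
\end{proof}

A \emph{DLR measure} is one whose conditional law on each $E_\Lambda$, given the other edges, is $\phi^\xi_\Lambda$ for the partition $\xi$ that those edges induce.

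\begin{corollary}\label{cor:zd}
On $\zset^d$, for $0<p<1$ and $0<q\leq1$, the random-cluster measures on growing boxes and tori converge to $\phi^1$, and every DLR measure equals $\phi^1$. The measure $\phi^1$ is tail trivial, and the probability of each local event is continuous in $(p,q)$.
\end{corollary}

\begin{proof}
Each measure in the first sentence restricts on $E_\Lambda$ to a mixture of the $\phi^\xi_\Lambda$, once the box or torus is large enough. So Theorem~\ref{thm:unique} applies.

Let $\calA$ be local, and let $\calB$ depend only on edges outside $E_\Lambda$. Then
\[
\big|\phi^1(\calA\cap\calB)-\phi^1(\calA)\phi^1(\calB)\big|\leq\osc(\Lambda).
\]
For local $\calB$ this follows from the domain Markov property by taking a limit, and for general $\calB$ by approximation. Hence the tail is trivial.

At all parameter values, $\phi^1(\calA)$ lies between $\min_\xi\phi^\xi_\Lambda(\calA)$ and $\max_\xi\phi^\xi_\Lambda(\calA)$. These bounds are continuous in $(p,q)$, and at any given point they can be made arbitrarily close. This proves continuity.
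\end{proof}

\section{Forests and connected subgraphs (Proof of Theorem~\ref{thm:zero})}\label{sec:zero}

Lemmas \ref{lem:mono} and~\ref{lem:minor} concern finite graphs and contain no constants depending on $q$, so they survive as $q\to0$. Only the uses of \eqref{eq:trivial} need to be replaced. We keep the notation $\phi^\xi_\Lambda$ for the limiting models, and take $F$ and $A$ as in the proof of Theorem~\ref{thm:exist}.

For the arboreal gas, put $p=\beta q$ and let $q\to0$. We have $k_B(\omega)+|\omega|\geq|V\setminus B|$, with equality exactly when $\omega$ is a forest in the graph with $B$ identified. So $q^{-|V\setminus B|}Z(B)$ tends to the sum $\widehat Z(B)$ of $\beta^{|\omega|}$ over those forests, and $\mu^B$ tends to the corresponding arboreal gas.

Define $\hat r_\Lambda$ and $\hat r^F_\Lambda$ as before, with $\widehat Z$ in place of $Z$. They are the limits of $q^{-|A|}r_\Lambda$ and $q^{-|A|}r^F_\Lambda$, so they are non-increasing in $\Lambda$. Both are at least $1$, since a forest remains a forest when an identification is undone. Hence $\phi^1_\Lambda(\omega\cap F=\emptyset)=\hat r^F_\Lambda/\hat r_\Lambda$ converges, and the wired limit exists.

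Lemma~\ref{lem:minor} with $R=\emptyset$ and $X=\partial\Lambda$ gives, for every $\xi$ and every event $\calA$ determined by the edges inside $W\subseteq\Lambda$,
\[
\phi^\xi_\Lambda(\calA)\geq\phi^1_\Lambda(\calA)-\phi^1_\Lambda(W\conn\partial\Lambda).
\]
The same bound holds for the complement of $\calA$. So all boundary conditions give the wired limit, provided that $\phi^1_\Lambda(v\conn\partial\Lambda)\to0$ for every vertex $v$.

For recurrent graphs this has a short proof, in the spirit of the resampling argument of~\cite{HH24}; the absence of percolation on $\zset^2$ is due to~\cite{BCHS21}. Identify $\partial\Lambda$ to a vertex $z$, and let $\rho_\Lambda$ be the effective resistance between $v$ and $z$. Classify forests by the set $D$ of vertices joined to $\{v,z\}$ and by their edges outside $D$. Within a class, a forest with $v\conn z$ corresponds to a spanning tree of the graph induced on $D$. A forest with $v\nconn z$ corresponds to a spanning forest of that graph with two trees separating $v$ from $z$, and has one edge fewer.

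If the induced graph is connected, then by Kirchhoff's formula the number of forests of the second kind, divided by the number of the first, is the resistance between $v$ and $z$ in that graph. By Rayleigh's monotonicity law this is at least $\rho_\Lambda$; see~\cite{LP16} for both facts. If it is not connected, there are no forests of the first kind. Summing over classes gives
\[
\phi^1_\Lambda(v\conn\partial\Lambda)\leq\frac{\beta}{\beta+\rho_\Lambda}.
\]
On a recurrent graph $\rho_\Lambda\to\infty$, which completes the proof for the arboreal gas.

For connected subgraphs, keep $p$ fixed and let $q\to0$, so that $Z(B)$ becomes $\Pp(k_B=0)$. Fix a vertex $o$, and let $\nu_\Lambda$ be the measure with roots $\partial\Lambda\cup o$. Choose a finite connected subgraph containing $A\cup\{o\}$, say with $n$ edges, and take $\Lambda$ large enough to contain it. By Harris's inequality, increasing events are positively correlated under $\Pp$. Requiring these $n$ edges to be open therefore gives
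\begin{equation}\label{eq:harris}
Z_\Lambda(\partial\Lambda\cup o)\geq p^n\,Z_\Lambda(\partial\Lambda\cup o\cup A).
\end{equation}
Repeat the proof of Theorem~\ref{thm:exist} with $o$ as an extra root. Both ratios are non-negative and non-increasing, and \eqref{eq:harris} keeps the denominator in \eqref{eq:closed} away from zero. So $\nu_\Lambda$ converges.

By Lemma~\ref{lem:mono}(a), the ratio $t_\Lambda=Z_\Lambda(\partial\Lambda)/Z_\Lambda(\partial\Lambda\cup o)$ decreases to a limit $t\geq0$. If $t>0$, then $r_\Lambda\geq tp^n$ by \eqref{eq:harris}, and \eqref{eq:closed} converges as before.

Suppose instead that $t=0$. If every cluster meets $\partial\Lambda\cup o$, if $v\conn\partial\Lambda$, and if a shortest path from $o$ to $v$ is open, then every cluster meets $\partial\Lambda$. For large $\Lambda$, Harris's inequality therefore gives
\[
\nu_\Lambda(v\conn\partial\Lambda)\leq p^{-\operatorname{dist}(o,v)}\,t_\Lambda ,
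\]
which tends to zero. Thus $\nu_\Lambda(\calG)\to1$ for any fixed $W$, where $R=\{o\}$ and $X=\partial\Lambda$. Lemma~\ref{lem:minor}, applied to a local event $\calA$ and to its complement, shows that $\phi^1_\Lambda(\calA)-\nu_\Lambda(\calA)\to0$. So the wired measures converge in this case too. \qed

\begin{thebibliography}{99}

\bibitem{BCH24}
Roland Bauerschmidt, Nicholas Crawford, and Tyler Helmuth.
\newblock Percolation transition for random forests in $d\geq3$.
\newblock {\em Invent. Math.}, 237, 2024.

\bibitem{BCHS21}
Roland Bauerschmidt, Nicholas Crawford, Tyler Helmuth, and Andrew Swan.
\newblock Random spanning forests and hyperbolic symmetry.
\newblock {\em Comm. Math. Phys.}, 381:1223--1261, 2021.

\bibitem{BFO25}
V.~Beffara, C.~Faipeur, and T.~Oke.
\newblock A new bound for the critical point of the FK model for $q<1$.
\newblock Preprint, 2025.

\bibitem{BH20}
Petter Br\"and\'en and June Huh.
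\newblock Lorentzian polynomials.
\newblock {\em Ann. of Math. (2)}, 192(3):821--891, 2020.

\bibitem{BK89}
R.~M. Burton and M.~Keane.
\newblock Density and uniqueness in percolation.
\newblock {\em Comm. Math. Phys.}, 121(3):501--505, 1989.

\bibitem{CJSSS04}
S.~Caracciolo, J.~L. Jacobsen, H.~Saleur, A.~D. Sokal, and A.~Sportiello.
\newblock Fermionic field theory for trees and forests.
\newblock {\em Phys. Rev. Lett.}, 93:080601, 2004.

\bibitem{FK72}
C.~M. Fortuin and P.~W. Kasteleyn.
\newblock On the random-cluster model. I. Introduction and relation to other models.
\newblock {\em Physica}, 57:536--564, 1972.

\bibitem{GP14}
Igor Gorodezky and Igor Pak.
\newblock Generalized loop-erased random walks and approximate reachability.
\newblock {\em Random Structures Algorithms}, 44(2):201--223, 2014.

\bibitem{Gri95}
Geoffrey Grimmett.
\newblock The stochastic random-cluster process and the uniqueness of random-cluster measures.
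\newblock {\em Ann. Probab.}, 23(4):1461--1510, 1995.

\bibitem{Gri06}
Geoffrey Grimmett.
\newblock {\em The Random-Cluster Model}.
\newblock Springer, 2006.

\bibitem{GW04}
G.~R. Grimmett and S.~N. Winkler.
\newblock Negative association in uniform forests and connected graphs.
\newblock {\em Random Structures Algorithms}, 24(4):444--460, 2004.

\bibitem{GJ21}
Heng Guo and Mark Jerrum.
\newblock Perfect simulation of the hard disks model by partial rejection sampling.
\newblock arXiv:1801.07342, 2018.

\bibitem{GJ19}
Heng Guo and Mark Jerrum.
\newblock A polynomial-time approximation algorithm for all-terminal network reliability.
\newblock {\em SIAM J. Comput.}, 48(3):964--978, 2019.

\bibitem{GJL19}
Heng Guo, Mark Jerrum, and Jingcheng Liu.
\newblock Uniform sampling through the Lov\'asz local lemma.
\newblock {\em J. ACM}, 66(3):Art.~18, 2019.

\bibitem{HH24}
Noah Halberstam and Tom Hutchcroft.
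\newblock Uniqueness of the infinite tree in low-dimensional random forests.
\newblock {\em Probab. Math. Phys.}, 5, 2024.

\bibitem{Hua23}
Xiangyu Huang.
\newblock On negative correlation of arboreal gas on some graphs.
\newblock Preprint, 2023.

\bibitem{Kah00}
Jeff Kahn.
\newblock A normal law for matchings.
\newblock {\em Combinatorica}, 20(3):339--391, 2000.

\bibitem{LP16}
Russell Lyons and Yuval Peres.
\newblock {\em Probability on Trees and Networks}.
\newblock Cambridge University Press, 2016.

\bibitem{McD81}
Colin McDiarmid.
\newblock General percolation and random graphs.
\newblock {\em Adv. Appl. Probab.}, 13(1):40--60, 1981.

\bibitem{Pem91}
Robin Pemantle.
\newblock Choosing a spanning tree for the integer lattice uniformly.
\newblock {\em Ann. Probab.}, 19(4):1559--1574, 1991.

\bibitem{SS05}
Alexander~D. Scott and Alan~D. Sokal.
\newblock The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma.
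\newblock {\em J. Stat. Phys.}, 118:1151--1261, 2005.

\bibitem{She85}
J.~B. Shearer.
\newblock On a problem of Spencer.
\newblock {\em Combinatorica}, 5(3):241--245, 1985.

\bibitem{Wag08}
David~G. Wagner.
\newblock Negatively correlated random variables and Mason's conjecture for independent sets in matroids.
\newblock {\em Ann. Comb.}, 12(2):211--239, 2008.

\bibitem{Wil96}
David~B. Wilson.
\newblock Generating random spanning trees more quickly than the cover time.
\newblock In {\em STOC}, pages 296--303, 1996.

\end{thebibliography}

\end{document}
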